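# The sharp dimension bound for amenable reflective quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be an arithmetic lattice in Isom(Hⁿ), and let R(Γ) be the subgroup generated by its reflections. We prove that for n ≥ 22 the quotient Γ/R(Γ) contains a non-abelian free group, unless R(Γ) is Conway's reflection group of II₂₅,₁. The bound 22 is sharp. For cocompact Γ the conclusion holds for all n ≥ 12. In particular, cocompact arithmetic hyperbolic reflection groups have dimension at most 11.

## 1. Introduction

Let Γ be a lattice in Isom(Hⁿ) = O⁺(n,1). The *reflective quotient* Γ/R(Γ) is isomorphic to a discrete group of hyperbolic isometries. Hence it is either virtually abelian or contains a non-abelian free group. We call Γ **small** in the first case, that is, when the reflective quotient is amenable.

### Previous results

For orthogonal groups of integral quadratic forms of signature (n,1), the following is known.

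* The quotient is infinite for n ≥ 30 (Vinberg [Vi2]), and in fact for n = 20 and n ≥ 22 (Esselmann [Es]). It can be finite for n = 21 (Borcherds [Bo]).
* For the even unimodular lattice II₂₅,₁, the quotient is the affine isometry group of the Leech lattice, and so is amenable (Conway [Co]).
* Answering a question of Sarnak, Meiri [Me] proved that the quotient contains a non-abelian free group for n ≥ 92.
* The main obstacle to non-amenability is the *quasi-reflective* (or parabolic) case, in which the quotient is infinite and fixes a cusp. Nikulin [Ni2] proved that in each dimension there are finitely many such lattices up to scaling. Non-sharp bounds on n are discussed in [Be2, §9] and [Wa, §5]; the bound as I recall it excludes n ≥ 43. The expected sharp bound is n ≤ 25. Barnard [Ba] deduced it from a conjecture of Burger, Li and Sarnak.
* Brandhorst and Mezzedimi [BM] proved n ≤ 25 under the stronger hypothesis that the lattice is even and the quotient by the reflections in norm 2 vectors alone is virtually abelian.

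For cocompact arithmetic lattices with *finite* reflective quotient, Vinberg [Vi2] proved n ≤ 29, and Kolpakov [Ko] recently obtained n ≤ 15. Belolipetsky [Be1] proved n ≤ 12 when the reflection group is a congruence subgroup. Examples are known up to n = 8 (Bugaenko [Bu]). Meiri announced a non-amenability result over number fields for unspecified large n.

### New results

Write W₂₅ for the reflection subgroup of O⁺(II₂₅,₁).

**Theorem A.** *Let Γ be an arithmetic lattice in Isom(Hⁿ), with n ≥ 22. Then Γ/R(Γ) contains a non-abelian free group, unless n = 25 and, after conjugation, W₂₅ ⊂ Γ ⊂ O⁺(II₂₅,₁). In that case the quotient is virtually Z²⁴.*

In the setting of [Me], this takes the following form.

**Corollary.** *Let f be a quadratic form of signature (n,1), integral on a lattice L, with n ≥ 22. Then O(f,L)/R(f,L) contains a non-abelian free group if and only if (L,f) is not a rescaling of II₂₅,₁.*

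Thus Meiri's bound 92 can be replaced by 26, and by 22 if one lattice is excluded. Both numbers are optimal, by the examples of Conway and Borcherds. This proves the expected bound for quasi-reflective lattices unconditionally. It also excludes n = 22, 23, 24 and gives uniqueness for n = 25.

**Theorem B.** *Let Γ be a cocompact arithmetic lattice in Isom(Hⁿ). Then Γ/R(Γ) contains a non-abelian free group if n ≥ 12. The same holds for n = 10, 11 unless the field of definition is Q(√5). In particular, compact arithmetic hyperbolic Coxeter polytopes have dimension at most 11.*

I do not claim that Theorem B is sharp. I also do not decide whether a small non-cocompact arithmetic lattice exists for n = 20.

### Methods and credit

Over Q we find two cusps whose root systems do not have full rank. The use of one such cusp goes back to Vinberg and Esselmann. The use of two appears, for norm 2 reflections, in [BM]. The new ingredient is a uniform construction from two Niemeier lattices (§3).

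Over other fields we prove an isoperimetric inequality for acute-angled polyhedra (§5). We compare it with the area of the mirrors, computed by Siegel's mean value theorem (§6). Comparing the volume of mirrors with total volume is an idea familiar from reflective modular forms; see [Ma].

## 2. Preliminaries

The mirrors of the reflections in Γ cut Hⁿ into *chambers*. These are locally finite convex polyhedra with dihedral angles at most π/2, and R(Γ) permutes them simply transitively. The stabiliser of a chamber is therefore isomorphic to Γ/R(Γ). We use two elementary facts.

**(S1)** If Γ is small, then so is every lattice containing Γ, and so is every finite-index subgroup of Γ containing R(Γ). Indeed, an inclusion of lattices induces a homomorphism of reflective quotients with finite-index image. In the second case this homomorphism is injective.

**(S2)** If the stabiliser of a chamber contains two parabolic elements with different fixed points, then Γ is not small. This is the ping-pong lemma.

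For a quadratic form Q, put B(x,y) = Q(x+y) − Q(x) − Q(y). The *norm* of x is B(x,x) = 2Q(x). Duals and determinants refer to B. A Z-lattice is *even* if Q is integer-valued on it. The reflection in r is
$$s_r(x)=x-\frac{B(x,r)}{Q(r)}\,r .$$

A *root* of a Z-lattice K is a primitive vector r with Q(r) > 0 and s_r(K) = K. The last condition is equivalent to B(r,K) ⊂ Q(r)Z. A positive definite lattice is *reflective* if its roots span it rationally.

A small lattice must contain a reflection, so the next lemma applies to it. The lemma is a variant of [Vi1, Lemma 7].

**Lemma 1.** *Let n ≥ 10, and let Γ be an arithmetic lattice containing a reflection. There exist:*

* *a totally real field k ⊂ R, with ring of integers 𝒪;*
* *a quadratic space (V,Q) over k, of signature (n,1) and positive definite at all other real places;*
* *an 𝒪-lattice L in V;*
* *a finite-index subgroup Γ₁ of Γ containing R(Γ),*

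*such that Γ₁ is a finite-index subgroup of O⁺(L). The lattice Γ is cocompact if and only if k ≠ Q.*

*Proof.* We use the classification of forms of orthogonal groups. It gives a totally real field k and a k-form 𝒜 of the algebra End(R^{n,1}), stable under the adjoint involution. The involution is positive at the other real places, and a finite-index subgroup of Γ lies in an order of 𝒜.

By Borel density, every finite-index subgroup of that subgroup spans 𝒜 over k. Hence Γ normalises 𝒜.

Let s ∈ Γ be a reflection. By Skolem–Noether, λs ∈ 𝒜 for some real λ ≠ 0. Its trace λ(n−1) lies in k, so s ∈ 𝒜. Thus 𝒜 contains the rank one idempotent (1−s)/2.

It follows that 𝒜 = End_k(V) for a k-form V of R^{n,1}. The involution is adjoint to a quadratic form on V, which we scale to have the stated signatures. The group Γ₁ = Γ ∩ 𝒜 contains R(Γ). It preserves an 𝒪-lattice because a finite-index subgroup does.

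The last assertion follows from Godement's criterion and Meyer's theorem. ∎

We shall use a version of Watson's transformation. If Q(L) ⊂ 𝒪 and 𝔭 is a prime of k, put
$$L'=\{x\in L:\ Q(x)\in\mathfrak p,\ B(x,L)\subset\mathfrak p\}. \tag{1}$$
This is an O(L)-invariant lattice with 𝔭L ⊂ L′ ⊂ L.

## 3. Two non-reflective lattices in one genus

An even lattice is *maximal* if it has no proper even overlattice. We recall three standard facts [OM].

* Every even lattice, of any rank, in a positive definite rational space E lies in a maximal even lattice on E.
* All maximal even lattices on E belong to one genus.
* By Hasse–Minkowski, every positive definite rational space of dimension at most dim E − 3 embeds in E.

**Proposition 2.** *Let E be a positive definite rational quadratic space of dimension m ≥ 21. If m = 24, assume that the maximal even lattices on E are not unimodular. Then E carries two non-isometric maximal even lattices, neither of which is reflective.*

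*Proof.* We construct a lattice K_h for each h ∈ {9, 13}.

**Construction.** Let M be the Niemeier lattice with root system A₈³ if h = 9, and with root system A₁₂² if h = 13 [CS, Ch. 16]. Let S ≅ A_{h−1} be the sublattice generated by one component. Let Ψ be the set of roots in the other components.

The lattice S is primitive in M. Indeed, A₁₂ has prime determinant, and the only proper even overlattice of A₈ is E₈, which has additional roots. Therefore Y = S^⊥ ⊂ M satisfies
$$\operatorname{rank}Y=25-h,\qquad Y^*/Y\cong\mathbf Z/h .$$
It is spanned rationally by Ψ.

Choose a standard sublattice X ≅ A₆ of S, and put P = X^⊥ ⊂ M. Then P has rank 18 and determinant 7, and it contains Y primitively. Since h ≥ 9, P also contains a norm 2 vector of S, which is orthogonal to Y.

Embed in E the lattice
$$P\quad\text{if } m\le24,\qquad\qquad P\oplus D_{m-21}\quad\text{if } m\ge25 .$$
This is possible because its rank is at most m − 3. Let K = K_h be a maximal even lattice on E containing it. Put T = K ∩ Y^⊥, so that
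$$\operatorname{rank}T=m-25+h. \tag{2}$$

**Step 1. Every norm 2 vector of K lies in Ψ or in T.**

Let r be such a vector, and let y ∈ P\* be its orthogonal projection to P ⊗ Q. If y = 0, then r ∈ T. Suppose y ≠ 0.

Since M is unimodular, there is x ∈ X\* with z = x + y ∈ M. Each coset of A₆ in A₆\* contains a vector of norm at most 12/7. We may therefore choose x so that
$$0<B(z,z)\le 2+\tfrac{12}{7}<4 .$$
Thus z has norm 2. If z ∈ Ψ, then y = z has norm 2, and so r = y ∈ Ψ. Otherwise z ∈ S. Then y = z − x is orthogonal to Y, and hence so is r.

**Step 2. Every root of K lies in Y ⊗ Q or in T.**

A reflection s_r of K permutes the irreducible components of the system of norm 2 vectors. These components have mutually orthogonal spans. The span of a component of rank at least 2 meets r^⊥ non-trivially, so s_r preserves it. Thus r lies in that span or is orthogonal to it. By Step 1, this applies to each component of Ψ.

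**Step 3. The projection T̃ of K to T ⊗ Q satisfies T̃/T ≅ Z/h.**

The cokernel of the projection P → Y\* is killed by h. It is also killed by 7, because P\* → Y\* is onto and 7P\* ⊂ P. So P projects onto Y\*, and hence so does K.

As det P is squarefree, P is primitive in K, and therefore Y is too. It follows that
$$\tilde T/T\cong K/(Y\oplus T)\cong Y^*/Y\cong\mathbf Z/h .$$

**Step 4. K is not reflective.**

Suppose that it is. By Step 2, the roots of K lying in T form a reduced root system Φ spanning T ⊗ Q. For x ∈ K and r ∈ Φ, the number B(x,r)/Q(r) is an integer. Thus
$$\mathbf Z\Phi\subset T\subset\tilde T\subset(\text{weight lattice of }\Phi).$$

For an irreducible root system, the weight lattice modulo the root lattice has order at most 4, except in type A_j, where it is Z/(j+1). Since h is a prime power greater than 4, Step 3 shows that
$$\Phi\text{ has a component of type }A_j\text{ with }j\ge h-1. \tag{3}$$

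If m ≤ 23, this contradicts (2).

If m = 24, then Φ has type A_{h−1}. It contains a vector of norm 2, so ZΦ ≅ A_{h−1}. Since [T̃ : T] = h, we must have T = ZΦ. Then det K = h·h/h² = 1, contrary to the hypothesis.

If m ≥ 25, then Φ contains D_{m−21}. The component containing it contains D₄, so it is not of type A. By (2), the other components have total rank at most h − 4. This contradicts (3).

**Step 5. K₉ and K₁₃ are not isometric.**

By Step 1, the system of norm 2 vectors of K₁₃ has a component A₁₂. That of K₉ consists of A₈² and of components in T, where rank T = m − 16.

If m ≤ 24, this rank is at most 8. If m ≥ 25, one component in T contains D_{m−21}, and the others have total rank at most 5. In neither case is there a component A₁₂. ∎

## 4. The non-cocompact case

Let U be the even unimodular lattice of signature (1,1). We use two published results.

**Nikulin** [Ni1, Corollaries 1.13.3 and 1.13.5]. *Let L be an indefinite even lattice such that L\*/L is generated by at most rank L − 3 elements. Then L is unique in its genus and has U as an orthogonal summand.*

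**Esselmann** [Es]; see also [Tu, §1]. *Every genus of positive definite integral lattices of rank at least 21 contains a non-reflective lattice.*

Let L be an even lattice of signature (n,1). For a primitive isotropic vector e ∈ L, put
$$K_e=(L\cap e^\perp)/\mathbf Ze .$$
This is an even positive definite lattice of rank n − 1. The next lemma is essentially due to Vinberg.

**Lemma 3.** *Some horoball centred at e meets only those mirrors of O⁺(L) that pass through e. If K_e is not reflective, then a parabolic element of O⁺(L) fixing e stabilises a chamber.*

*Proof.* Realise Hⁿ as a sheet of B(z,z) = −1. Let r be a root with B(r,e) ≠ 0. Then |B(r,e)| ≥ Q(r), so the unit normal ν = r/√(2Q(r)) satisfies |B(ν,e)| ≥ 1/√2.

For z on the mirror of r, isotropy of e gives |B(z,e)| ≥ |B(ν,e)|. So this mirror misses the horoball |B(z,e)| < 1/√2.

Now suppose that K_e is not reflective. Choose y ∈ L ∩ e^⊥ whose image in K_e is non-zero and orthogonal to all roots of K_e. The Eichler transformation
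$$g(x)=x+B(x,e)y-B(x,y)e-Q(y)B(x,e)e$$
is a parabolic element of O⁺(L) fixing e.

A root r of L orthogonal to e induces a reflection of K_e. Hence B(r,y) = 0 and g(r) = r.

Take a point z in the horoball that lies on no mirror. No mirror through e separates z from gz, because g fixes its root. No other mirror separates them, because the horoball is convex and g-invariant. So g stabilises the chamber of z. ∎

All chambers are conjugate, so Lemma 3 and (S2) give the following criterion.

**(S3)** *If two non-isometric non-reflective lattices occur among the K_e, then O⁺(L) is not small.*

### Proof of Theorem A for non-cocompact Γ

Let Γ be small, with n ≥ 22. Take Γ₁ and (V,Q) from Lemma 1, with k = Q.

**Choice of lattice.** Consider the pairs (L, cQ) such that c is a positive rational number, L is a Γ₁-invariant lattice in V, and cQ(L) ⊂ Z. Choose one with least |det|, and rename its form Q. By (S1), O⁺(L) is small.

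Let p be a prime, and write [L : L′] = p^a, with L′ as in (1). The pair (L′, Q/p) is also admissible, and its determinant is p^{2a−n−1} det L. Hence a ≥ (n+1)/2.

On the radical of B mod p, the function Q mod p is additive, with kernel L′/pL. So B mod p has rank at least a − 1 ≥ 3. As this holds for every p, Nikulin's theorem applies. Thus L is unique in its genus, and
$$L=U\oplus K,\qquad \operatorname{rank}K=n-1\ge21 .$$

**Every lattice in the genus of some K_e is itself isometric to some K_{e′}.** Write V = H ⊕ E, where H is a hyperbolic plane containing e, and identify K_e with a lattice on E.

Another lattice K̂ in its genus can be realised on E. Its completions are then g_p(K_e ⊗ Z_p), where g_p ∈ O(E ⊗ Q_p) and almost all g_p are trivial. Extend each g_p by the identity on H.

The lattice L̂ with completions g_p(L ⊗ Z_p) contains e as a primitive vector, and (L̂ ∩ e^⊥)/Ze = K̂. Since L̂ lies in the genus of L, it is isometric to L. This proves the claim.

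**K is maximal.** Suppose not. Then there is y ∈ K\* with Q(y) ∈ Z whose order c in K\*/K is greater than 1. Let u, u′ be an isotropic basis of U with B(u,u′) = 1, and put
$$e=c\,(y+u-Q(y)u').$$
This is a primitive isotropic vector of L with B(e,L) = cZ. Consequently det K_e = (det K)/c².

Thus K_u ≅ K and K_e lie in different genera. By Esselmann's theorem, each of these genera contains a non-reflective lattice. By the previous claim, this contradicts (S3).

**Conclusion.** Apply Proposition 2 to K ⊗ Q. Together with the claim and (S3), it shows that K is unimodular of rank 24. So L ≅ II₂₅,₁, and R(Γ) ⊂ W₂₅.

Choose e such that K_e is the Leech lattice. This lattice has no roots, so no mirror of W₂₅ passes through e. By Lemma 3, some chamber of W₂₅ contains a horoball and is stabilised by a parabolic element fixing the centre of that horoball. By transitivity, the same holds for every chamber of W₂₅. Different chambers give different centres, since horoballs with a common centre overlap.

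If R(Γ) ≠ W₂₅, then a chamber of Γ₁ contains two chambers of W₂₅. Suitable powers of the two corresponding parabolic elements lie in Γ₁ and stabilise this larger chamber. This contradicts (S2).

So R(Γ) = W₂₅. The group Γ permutes the mirrors of W₂₅, and hence permutes the norm 2 vectors of L. These generate L, so Γ ⊂ O⁺(L).

Conversely, for a lattice Γ between W₂₅ and O⁺(II₂₅,₁), the reflective quotient is virtually Z²⁴ by [Co]. ∎

### Proof of the Corollary

Since O(f,L) = {±1} × O⁺(f,L), we can apply the case of Theorem A just proved. It remains to show that a W₂₅-invariant lattice L in R^{25,1} is a scalar multiple of M = II₂₅,₁.

Write M = U ⊕ E₈³. It is generated by the following norm 2 vectors:

* the simple roots of E₈³;
* the vectors u + α, for one simple root α of each E₈;
* the vector u + u′.

Joining two generators when their inner product is ±1 gives a connected graph.

For a generator r, let I_r = {c ∈ R : cr ∈ L}. Applying reflections shows that adjacent generators have the same I_r. So I_r = I is independent of r. Also B(x,r) ∈ I for all x ∈ L, because x − s_r(x) ∈ L.

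Thus I = cZ for some c > 0, and cM ⊂ L ⊂ cM\* = cM. ∎

## 5. An isoperimetric inequality

For a lattice Γ, let μ_ε(z) be the number of mirrors within distance ε of z. Let μ̄_ε be its mean over Γ\Hⁿ.

**Proposition 4.** *If Γ is a small cocompact lattice in Isom(Hⁿ), then*
$$\liminf_{\varepsilon\to0}\frac{\bar\mu_\varepsilon}{\varepsilon}\ \ge\ \sqrt2\,\frac{(n-1)^2}{n-\frac12}\ >\ \sqrt2\,\Big(n-\frac32\Big).$$

The usual linear isoperimetric inequality would give the lower bound n − 1. The improvement comes from the dihedral angles being at most π/2.

*Proof.* Let C be a closed chamber. Its stabiliser acts cocompactly on C, is elementary, and contains no parabolic elements. So it has a finite-index subgroup Θ that is either trivial or generated by a loxodromic element.

Let vol be the volume of Θ\C, and let area be the (n−1)-volume of its boundary. The mean μ̄_ε can be computed on Θ\C. Also μ_ε ≥ 1 on the ε-collar of the boundary, which has volume ε·area + o(ε). It therefore suffices to prove the lower bound for area/vol.

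**A vector field.** Use the hyperboloid model, with Lorentz product ⟨ , ⟩. If Θ is trivial, let w be a point of C. Otherwise let w be a future null vector representing a fixed point of Θ; that point lies in the closure of C. In both cases ⟨w,ν⟩ ≤ 0 for every outward unit normal ν of a facet of C.

Put φ(z) = −⟨z,w⟩ and X = ∇ log φ. The field X is Θ-invariant. The Hessian of φ is φ times the metric, and |∇φ|² = φ² + ⟨w,w⟩. Hence
$$|X|\le1,\qquad \nabla_YX=Y-\langle X,Y\rangle X .$$

On each facet put x = ⟨X,ν⟩ = −⟨w,ν⟩/φ, so that 0 ≤ x ≤ 1. Since div X = n − |X|² ≥ n − 1, the divergence theorem gives
$$(n-1)\,\mathrm{vol}\le\int_{\Theta\backslash\partial C}x. \tag{4}$$

**Divergence on the facets.** Put c = 1/√2. On each facet let X^⊤ = X − xν, and consider the tangent field Z = (x − c)X^⊤. Within the facet,
$$\operatorname{div}X^\top=n-1-|X^\top|^2,\qquad \nabla x=-xX^\top .$$
Therefore
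$$\operatorname{div}Z=(n-1)(x-c)-(2x-c)|X^\top|^2 .$$

We have 0 ≤ |X^⊤|² ≤ 1 − x², and
$$(2x-c)(1-x^2)=\tfrac c2-(x-c)^2(2x+3c)\le\tfrac c2 .$$
So (2x − c)|X^⊤|² ≤ c/2, whatever the sign of 2x − c. This gives
$$\operatorname{div}Z\ge(n-1)x-c\,(n-\tfrac12). \tag{5}$$

**Flux through the codimension two faces.** Consider a face where facets with normals ν₁ and ν₂ meet. Put κ = −⟨ν₁,ν₂⟩. The angle condition gives 0 ≤ κ < 1.

The outward conormal of the first facet is (ν₂ + κν₁)/√(1−κ²), and symmetrically for the second. Write x_i = ⟨X,ν_i⟩ and σ = x₁ + x₂. The sum of the two outward flux densities of Z, multiplied by √(1−κ²), is
$$(x_1-c)(x_2+\kappa x_1)+(x_2-c)(x_1+\kappa x_2)
=\frac{1+\kappa}{2}\,\sigma(\sigma-2c)-\frac{1-\kappa}{2}(x_1-x_2)^2 .$$
This is at most 0, because 0 ≤ σ ≤ |ν₁ + ν₂| ≤ √2 = 2c.

Apply the divergence theorem on each facet of Θ\C and sum. The total integral of div Z is at most 0. By (4) and (5),
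$$(n-1)^2\,\mathrm{vol}\le(n-1)\int_{\Theta\backslash\partial C} x\le c\,(n-\tfrac12)\,\mathrm{area}. \qquad∎$$

## 6. The density of mirrors

Let n ≥ 10 and N = n + 1. Take k ≠ Q, V and Γ₁ as in Lemma 1. Let d, Δ and h⁺ be the degree, discriminant and narrow class number of k. Put
$$s_j=\frac{(2\pi)^{j/2}}{\Gamma(j/2)},$$
where Γ here denotes Euler's gamma function.

Choose L maximal among the Γ₁-invariant 𝒪-lattices with Q(L) ⊂ 𝒪. For a prime 𝔭, define L′ by (1), and put
$$L''=\{x\in L':\ Q(x)\in\mathfrak p^2,\ B(x,L')\subset\mathfrak p^2\}.$$
The lattice 𝔭⁻¹L″ is Γ₁-invariant and contains L, and Q is integral on it. By maximality,
$$L''=\mathfrak pL. \tag{6}$$

**Proposition 5.** *For the group O⁺(L),*
$$\limsup_{\varepsilon\to0}\frac{\bar\mu_\varepsilon}{\varepsilon}\le\sqrt2\;s_n\,s_{n+1}^{\,d-1}\,\zeta(5)^d\,h^+\,\Delta^{-n/2}\,\theta ,$$
*where θ = 1 for odd n, and θ = ∏_{𝔭|2} 1.004·|𝒪/𝔭|^{−1/2} < 1 for even n.*

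The proof occupies the rest of this section.

### 6.1. The mean value formula

Every mirror is r^⊥ for some r ∈ V with Q(r) totally positive. Let t run through representatives of the totally positive square classes of k. Each mirror then corresponds to exactly one t and one pair ±r with Q(r) = t and s_r(L) = L.

Fix z₀ ∈ Hⁿ, and let X_t be the quadric Q = t. For each place v define Ω_v(t) ⊂ X_t(k_v) as follows.

* At the indefinite place, it consists of the r with dist(z₀, r^⊥) ≤ ε.
* At the other real places, it is all of X_t(k_v).
* At a finite place, it consists of the r with s_r(L_v) = L_v.

Fix a basis of V. Let vol_v be the measure on X_t(k_v) given by the form dx₁⋯dx_N/dQ. Here we use Lebesgue measure on R, and the Haar measure on k_𝔭 that gives 𝒪_𝔭 volume 1.

Let G = Spin(V), let 𝔸 be the adele ring of k, and let F be the characteristic function of ∏_v Ω_v(t). Siegel's mean value theorem, in Weil's adelic form [We], states that
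$$\int_{G(k)\backslash G(\mathbb A)}\ \sum_{r\in X_t(k)}F(g^{-1}r)\,dg=\Delta^{-n/2}\prod_v\operatorname{vol}_v\Omega_v(t), \tag{7}$$
where dg is the invariant probability measure.

We recall why it holds for the spin group. The set X_t(k) is non-empty by Hasse–Minkowski. The group G(k) acts transitively on it, by Witt's theorem and because SO(V) and SO(r^⊥) have the same group of spinor norms [OM, 101:8]. Both G and the stabiliser Spin(r^⊥) have Tamagawa number 1. Unfolding the integral gives (7).

By strong approximation, G(𝔸) is the product of G(k), G(k ⊗ R) and the stabiliser of L in the finite adelic group. Hence the left side of (7) is twice the mean number of mirrors of class t within distance ε of a point of O⁺(L)\Hⁿ.

Let δ be the Gram determinant of B in the chosen basis, and put
$$\nu_v(t)=|\delta|_v^{1/2}\,|t|_v^{1-N/2}\operatorname{vol}_v\Omega_v(t).$$
This number is unchanged by a local change of basis, by t ↦ c²t, and by (Q,t) ↦ (cQ,ct). The product formula and (7) give
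$$\bar\mu_\varepsilon=\tfrac12\,\Delta^{-n/2}\sum_t\prod_v\nu_v(t). \tag{8}$$

### 6.2. Real places

At a definite place we may take Q = |x|²/2 and t = 1. This gives ν_v(t) = s_{n+1}.

At the indefinite place take Q = (|x|² − y²)/2, t = 1 and z₀ = (0,1). The distance condition becomes |y| ≤ √2 sinh ε. Therefore, independently of t,
$$\nu_v(t)=s_n\int_{|y|\le\sqrt2\sinh\varepsilon}\Big(1+\frac{y^2}2\Big)^{n/2-1}dy=2\sqrt2\,s_n\,\varepsilon+O(\varepsilon^3). \tag{9}$$

### 6.3. Finite places

Fix a prime 𝔭 with residue field of order q. Let λ_𝔭 be the supremum of ν_𝔭(t) over t of even valuation, plus its supremum over t of odd valuation.

**Lemma 6.** *We have λ_𝔭 ≤ 1 + q⁻⁵. If q and n are both even, then λ_𝔭 ≤ 1.004 q^{−1/2}(1 + q⁻⁵).*

*Proof.* We work over 𝒪_𝔭, with uniformiser π, and omit the subscript 𝔭 from the lattices. Give L′ the integral form Q′ = Q/π.

By (6), applying the same operation to (L′,Q′) gives (πL, Q/π²) ≅ (L,Q). So L and L′ play symmetric roles. Put
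$$a=\dim L/L',\qquad b=\dim L'/\pi L,\qquad a+b=N .$$
Let η = 1 if q is even and at least one of a, b is odd. Let η = 0 otherwise.

**Determinants.** The radical of B mod 𝔭 contains L′/πL, so ord det L ≥ b. If q is even, then B mod 𝔭 is alternating and has even rank. In that case the inequality is strict when a is odd. The symmetric statements hold for L′. Since ord det(L′,Q′) = ord det L + 2a − N, we obtain
$$\operatorname{ord}\det L-b=\operatorname{ord}\det(L',Q')-a\ge\eta. \tag{10}$$

**Reflections.** Suppose that r is primitive in L and s_r(L) = L. Then B(r,L) ⊂ Q(r)𝒪_𝔭. So either Q(r) is a unit or r ∈ L′.

In the second case r is primitive in L′, lies outside L″ = πL, and s_r preserves L′. The same argument then shows that Q′(r) is a unit. Therefore
$$\Omega_{\mathfrak p}(t)\subset\{r\in L:Q(r)=t\}\quad\text{if }\operatorname{ord}t=0,$$
$$\Omega_{\mathfrak p}(t)\subset\{r\in L':Q'(r)=t/\pi\}\quad\text{if }\operatorname{ord}t=1 .$$
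It remains to bound the densities with which L and L′ represent units.

**A rough density bound.** Let f = Q + ℓ + c on L, where the linear form ℓ and the constant c are integral. Give L measure 1, and set
$$\alpha_j(f)=q^j\operatorname{meas}\{x\in L:f(x)\in\mathfrak p^j\}.$$
Call a zero x of f mod 𝔭 *singular* if B(x,·) + ℓ ≡ 0 mod 𝔭.

For j ≥ 1, Hensel's lemma shows that each non-singular zero in L/πL contributes q^{1−N} to α_j(f). These zeros contribute at most 2 in total, since a non-zero polynomial of degree at most 2 has at most 2q^{N−1} zeros.

If x₀ is a singular zero, then the singular zeros form exactly the coset x₀ + L′. The function f′(y) = f(x₀+y)/π is a polynomial of the same kind on (L′,Q′). This coset contributes q^{1−a}α_{j−1}(f′).

Put
$$\beta_i=\frac{2(1+q^{1-i})}{1-q^{2-N}} .$$
Then β_a = 2 + q^{1−a}β_b and β_b = 2 + q^{1−b}β_a. Starting from α₀ = 1, induction gives α_j ≤ β_a for all such polynomials on L, and α_j ≤ β_b for all those on L′.

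**Representing a unit.** Let t be a unit, and put α = lim_j α_j(Q − t). This is the volume of {r ∈ L : Q(r) = t}, computed in a basis of L. If a = 0, then α = 0. Suppose a ≥ 1.

The form Q mod 𝔭 descends to L/L′, and it has no non-trivial zero in the radical of its bilinear form. So this radical is zero, except when q is even and a is odd, in which case it is a line.

If the radical is zero, the equation Q = t has q^{a−1}(1 ± q^{−⌊a/2⌋}) solutions in L/L′. All are non-singular, so α ≤ 1 + q^{−⌊a/2⌋}.

If the radical is a line, the reduced form is Q₀ + z² with Q₀ non-degenerate. There are q^{a−1} solutions, exactly one of which is singular. Since q^{2−N} ≤ 1/512,
$$\alpha\le1-q^{1-a}+q^{1-a}\beta_b
=1-q^{1-a}+\frac{2(q^{1-a}+q^{2-N})}{1-q^{2-N}}\le1.004\,(1+q^{1-a}).$$

Combine these bounds with (10), and put ρ = (1.004 q^{−1/2})^η ≤ 1. For t of even valuation we get
$$\nu_{\mathfrak p}(t)\le\rho\,q^{-b/2}\,(1+q^{-\lfloor a/2\rfloor}),$$
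and ν_𝔭(t) = 0 if a = 0. For t of odd valuation, the same holds with a and b exchanged.

If ab = 0, it follows that λ_𝔭 ≤ ρ(1 + q^{−⌊N/2⌋}) ≤ ρ(1 + q⁻⁵). If a, b ≥ 1, then
$$\lambda_{\mathfrak p}\le\rho\,(q^{-a/2}+q^{-b/2}+2q^{-n/2})\le\rho\,(q^{-1/2}+3q^{-n/2})<\rho .$$
Finally, η = 1 whenever q is even and N is odd. ∎

### 6.4. Summing over square classes

Consider the group of totally positive square classes that have even valuation at every prime. Sending t to the class of the ideal 𝔞 with 𝔞² = (t) maps this group to the class group. The kernel is the group of totally positive units modulo squares of units. So the group has order at most h⁺.

Hence at most h⁺ classes t have any prescribed pattern of parities of valuations. By Lemma 6,
$$\sum_t\prod_{\mathfrak p}\nu_{\mathfrak p}(t)\le h^+\prod_{\mathfrak p}\lambda_{\mathfrak p}\le h^+\theta\,\zeta_k(5)\le h^+\theta\,\zeta(5)^d .$$
Together with (8) and §6.2, this proves Proposition 5. ∎

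## 7. Proof of Theorem B

Let Γ be a small cocompact arithmetic lattice, with n ≥ 10. By (S1), the group O⁺(L) of §6 is small.

The recursion s_{j+2} = (4π/j)s_j shows that the largest s_j with j odd is s₁₃ = 535.7…, and the largest with j even is s₁₄ = 536.9…. Since 537·ζ(5) < 557, Propositions 4 and 5 give
$$n-\tfrac32<557^{\,d}\,h^+\,\Delta^{-n/2}\,\theta. \tag{11}$$
The left side is at least 8.5.

**Reduction to five fields.** Put m_d = (d^d/d!)². By Minkowski's theorem, Δ ≥ m_d, and every ideal class contains an integral ideal of norm at most (Δ/m_d)^{1/2}. So the class number is at most
$$\sum_{\mathfrak a\subset\mathcal O}\frac{\Delta/m_d}{|\mathcal O/\mathfrak a|^2}=\frac{\Delta}{m_d}\,\zeta_k(2).$$
Therefore h⁺ ≤ 2^{d−1}ζ(2)^d Δ/m_d. Since 2·557·ζ(2) < 1833, inequality (11) implies
$$8.5<F(d,\Delta):=\frac{1833^{\,d}}{2\,m_d\,\Delta^4}.$$

The smallest discriminants of totally real fields are classical; see [Vo]. They are 5, 8, 12, 13, 17 in degree 2, and 49, 81 in degree 3. The minima in degrees 4, 5 and 6 are 725, 14641 and 300125. Direct calculation gives:

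| d | lower bound on Δ | upper bound on F |
|---|---|---|
| 2 | 17 | 5.1 |
| 3 | 81 | 3.6 |
| 4 | 725 | 0.2 |
| 5 | 14641 | 0.001 |
| 6 | 300125 | 0.001 |
| ≥ 7 | m_d | 2.6 |

For the last row, m₇ > 26699 gives F(7,m₇) < 2.6. For d ≥ 7 we have m_{d+1}/m_d = (1+1/d)^{2d} > 6, and 6⁵ > 1833. So F(d,m_d) decreases with d.

Only the fields with Δ = 5, 8, 12, 13, 49 remain. Their narrow class numbers are 1, 1, 2, 1, 1.

**Δ = 12, 13, 49.** The right side of (11) is less than 2.5, 0.9 and 0.7 respectively. These fields are excluded.

**Δ = 8.** For n ≥ 11, the right side of (11) is at most 557²/8^{11/2} < 3.4. For n = 10 we have θ < 0.71, and the right side is less than 0.71·557²/8⁵ < 6.8. This field is excluded.

**Δ = 5.** For n ≥ 13, the right side of (11) is at most 557²/5^{13/2} < 8.9, while the left side is at least 11.5. For n = 12 we have θ = 0.502, because 2 is inert. The right side is then 0.502·557²/5⁶ < 10, while the left side is 10.5.

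Hence k = Q(√5) and n ≤ 11. This proves Theorem B, and with it the cocompact case of Theorem A. ∎
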